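\documentclass[12pt]{amsart}
\usepackage{amssymb,amsmath,amsthm,mathtools}
\usepackage[margin=1.1in]{geometry}
\usepackage[colorlinks=true,citecolor=blue,linkcolor=blue]{hyperref}

\def\p{\partial}
\def\R{\mathbb R}
\def\C{\mathbb C}
\def\E{\mathbb E}
\def\eps{\epsilon}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\codim}{codim}
\DeclareMathOperator{\re}{Re}
\DeclarePairedDelimiter\norm{\lVert}{\rVert}
\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\title[The Calder\'on problem for $H^1$ conductivities]{Uniqueness in the Calder\'on problem for bounded conductivities with square integrable gradient}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We consider the Calder\'on problem in a bounded Lipschitz domain of dimension $n\ge3$. We prove that scalar conductivities that are bounded above and below, and have one derivative in $L^2$, are determined by their Dirichlet-to-Neumann maps. This contains Brown's conjecture on $W^{1,n}$ conductivities in all dimensions, and lowers the exponent from $n$ to $2$. The proof rests on a Lipschitz stability estimate for the conjugated equation, valid under finitely many linear constraints, and on the fact that there are many more exponential solutions than constraints. For bounded conductivities in $H^s$, $s>1$, we also obtain logarithmic stability.
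\end{abstract}
\maketitle

\section{Introduction}

The Calder\'on problem \cite{Cal80} asks whether the electrical conductivity of a body is determined by measurements of voltages and currents on its boundary. It is the model problem of electrical impedance tomography. Since real media are rarely smooth, a central question is how much regularity uniqueness requires. In the plane none is needed, by the theorem of Astala and P\"aiv\"arinta \cite{AP06}. We are concerned with dimensions $n\ge3$.

Sylvester and Uhlmann \cite{SU87} proved uniqueness for smooth conductivities by constructing exponentially growing solutions. The regularity was lowered to about $3/2$ derivatives in \cite{Bro96,PPU03,BT03}. Haberman and Tataru \cite{HT13} reached $C^1$ by using spaces adapted to the conjugated Laplacian and averaging over the parameters, and Caro and Rogers \cite{CR16} treated all Lipschitz conductivities. Brown conjectured that a gradient in $L^p$, $p\ge n$, is enough, see \cite{BT03,Hab15}. Haberman \cite{Hab15} proved this for $n=3,4$. For $n\ge5$, the results of \cite{Hab15,HKL21,PV21} use Fourier restriction theory and require more than one derivative. H\"older continuous conductivities are studied in the recent preprint \cite{Liu26}. The H\"older classes of exponent less than one neither contain nor are contained in the class considered here.

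The exponent $p=n$ is a natural barrier. It is the scale invariant one, and for $p<n$ there are vector fields $F\in L^p$ for which $\Delta+F\cdot\nabla$ has compactly supported null solutions \cite{KT02}. Below this exponent, therefore, the size of the gradient cannot yield the Carleman estimates on which the construction of exponential solutions is based. To our knowledge, uniqueness in $W^{1,p}\cap L^\infty$ has not been proved for any $p<n$.

Our approach resembles an idea from computational unique continuation. Burman and Oksanen \cite{BO23} do not try to improve the poor stability of that problem for all functions. They impose a linear constraint, namely that the trace lies in a finite dimensional space, prove that the constrained problem is Lipschitz stable, and build the constraint into the equations that they solve. Our construction of exponential solutions also uses a linear constraint. There are two differences. Our constraint has finite codimension, and it need not be assumed a priori, because in an inverse boundary value problem the traces are at our disposal. At frequency $\lambda$ we use a family of about $\lambda^{n-2}$ exponentials, while for a conductivity in $H^1\cap L^\infty$ only $o(\lambda^{n-2})$ constraints are needed to restore stability. We do not show that any single exponential can be corrected to a solution. We show this for the linear combinations in a subspace of almost full dimension, and that is enough for uniqueness.

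We first prove the constrained stability estimate, counting the constraints with Cwikel's theorem \cite{Cwi77} (Section \ref{sec:Lip}). We then construct the solutions and prove uniqueness (Section \ref{sec:Fam}), and finally allow for errors in the data (Section \ref{sec:Pert}). Several tools are borrowed. The function space and the averaging come from \cite{HT13,Hab15}, and conjugation by a mollified conductivity goes back to \cite{PPU03}. The linear algebra is a variant of the familiar fact that a matrix with a large diagonal and a moderate Hilbert--Schmidt norm has large rank, see \cite{Alo09}. No restriction estimates are used.

\section{Problem setting}\label{sec:setting}

Let $\Omega\subset\R^n$, $n\ge3$, be a bounded Lipschitz domain. A conductivity is a real function $\gamma\in L^\infty(\Omega)$ with positive essential infimum. Its Dirichlet-to-Neumann map $\Lambda_\gamma:H^{1/2}(\p\Omega)\to H^{-1/2}(\p\Omega)$ is given by
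\[
\langle\Lambda_\gamma f,w\rangle=\int_\Omega\gamma\nabla u\cdot\nabla\bar w\,dx,\qquad w\in H^1(\Omega),
\]
where $u\in H^1(\Omega)$ solves $\dv(\gamma\nabla u)=0$ with $u|_{\p\Omega}=f$. Solutions are complex valued and the dot product is bilinear. We will show that, for conductivities $\gamma_1,\gamma_2\in H^1(\Omega)$,
\begin{equation}\label{main}
\Lambda_{\gamma_1}=\Lambda_{\gamma_2}\quad\Longrightarrow\quad\gamma_1=\gamma_2,
\end{equation}
see Theorem \ref{th_unique}. Such conductivities may be discontinuous. For instance, if $0\in\Omega$ then $2+x_1/|x|$ belongs to $H^1(\Omega)$ but not to $W^{1,n}(\Omega)$.

Throughout the paper, for $l=1,2$,
\[
\beta_l=\tfrac12\log\gamma_l,\qquad
\norm{\beta_l}_{H^1(\Omega)}+\norm{\beta_l}_{L^\infty(\Omega)}\le K,\qquad
\delta=\norm{\Lambda_{\gamma_1}-\Lambda_{\gamma_2}}_{H^{1/2}\to H^{-1/2}}.
\]
The constants in $\lesssim$ and $\simeq$ depend only on $\Omega$ and $K$. Norms and integrals with no domain indicated are over $\R^n$, and the Fourier transform is unitary.

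Boundary determination at this regularity is due to Brown \cite{Bro01}. We include a short proof using singular solutions, in the manner of \cite{Ale90}.

\begin{lemma}\label{lem_bdry}
The traces satisfy $\norm{\gamma_1-\gamma_2}_{L^\infty(\p\Omega)}\lesssim\delta$.
\end{lemma}
\begin{proof}
By \cite[Section 5.3]{EG92}, for almost every $x_0\in\p\Omega$ the mean of $|\gamma_l-\gamma_l(x_0)|$ over $\Omega\cap B(x_0,h)$ tends to zero with $h$. Fix such a point. For small $h>0$ choose $y_h$ with $|y_h-x_0|=h$ and $\operatorname{dist}(y_h,\Omega)\gtrsim h$. The function $H_h=h^{n/2}\p_{x_1}|x-y_h|^{2-n}$ is harmonic in $\Omega$, and there
\[
|\nabla H_h|^2\simeq h^n(h+|x-x_0|)^{-2n}.
\]
Thus $\norm{H_h}_{H^1(\Omega)}\simeq\norm{\nabla H_h}_{L^2(\Omega)}\simeq1$. Summation over dyadic annuli and dominated convergence give $(\gamma_l-\gamma_l(x_0))\nabla H_h\to0$ in $L^2(\Omega)$. By the energy estimate, the solution for $\gamma_l$ with trace $H_h$ differs from $H_h$ by $o(1)$ in $H^1(\Omega)$. Hence
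\[
\langle\Lambda_{\gamma_l}H_h,H_h\rangle=\gamma_l(x_0)\norm{\nabla H_h}^2_{L^2(\Omega)}+o(1),
\]
and the claim follows by subtraction.
\end{proof}

In Sections \ref{sec:Lip} and \ref{sec:Fam} we assume that the traces agree, as they do if $\delta=0$. We extend $\beta_1$ to a compactly supported function in $H^1(\R^n)\cap L^\infty(\R^n)$, using Stein's extension operator \cite[Ch. VI]{Ste70} and a fixed cutoff. We set $\beta_2=\beta_1$ outside $\Omega$, and $\gamma_l=e^{2\beta_l}$ on $\R^n$. Then $\norm{\beta_l}_{H^1}+\norm{\beta_l}_{L^\infty}\lesssim1$. We fix an open ball $B$ containing all points within distance one of $\Omega$ or of the support of the cutoff.

\section{Lipschitz stability}\label{sec:Lip}

Fix a real even function $\phi\in C_0^\infty(B(0,1))$ with integral one. For $\lambda\ge1$ we write
\[
b_l=\lambda^n\phi(\lambda\,\cdot)*\beta_l,\qquad F_l=\nabla b_l,\qquad a_l=e^{2(\beta_l-b_l)},
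\]
and we drop the index $l$ when it plays no role. The functions $b$ and $a-1$ are supported in $B$. Our small parameter is
\[
\eps=\eps(\lambda)=\lambda^{-1}+\sum_{l=1}^2\left(\lambda\norm{\beta_l-b_l}_{L^2}+\lambda^{-1}\norm{\nabla F_l}_{L^2}\right).
\]
By Plancherel's theorem the sum is at most a constant times
$\sum_l\norm{\min(|k|,|k|^2/\lambda)\hat\beta_l(k)}_{L^2}$. Dominated convergence gives
\begin{equation}\label{eps_to_0}
\eps(\lambda)\to0\quad\text{as }\lambda\to\infty,
\end{equation}
and we only consider $\lambda$ for which $\eps\le1$. There holds
\begin{equation}\label{coeff}
a\simeq1,\quad |F|\lesssim\lambda,\quad|\nabla F|\lesssim\lambda^2,\quad
\norm{F}_{L^2}\lesssim1,\quad\norm{a-1}_{L^2}\lesssim\eps/\lambda.
\end{equation}
Moreover $\int|F|^4=-\int b\dv(|F|^2F)\lesssim\norm{F}_{L^4}^2\norm{\nabla F}_{L^2}$, so that $\norm{F}_{L^4}^2\lesssim\eps\lambda$. Therefore the weight
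\[
m=\sum_{l=1}^2\left(|a_l-1|+\lambda^{-2}|\nabla F_l|+\lambda^{-2}|F_l|^2\right)
\]
is supported in $B$ and satisfies
\begin{equation}\label{m_bound}
0\le m\lesssim1,\qquad\norm{m}_{L^2}\lesssim\eps/\lambda.
\end{equation}

Let $\rho\in\R^n$ with $\tau=|\rho|\in[\lambda,2\lambda]$. For $v,w\in H^1_{\rm loc}(\R^n)$, one of them compactly supported, consider the conjugated form
\begin{align*}
A(v,w)&=\int\gamma\,\nabla(e^{\rho\cdot x-b}v)\cdot\nabla(e^{-\rho\cdot x-b}\bar w)\,dx\\
&=\int a\,(\nabla+\rho-F)v\cdot(\nabla-\rho-F)\bar w\,dx.
\end{align*}
An integration by parts gives $A=A_0+M$, where
\begin{align}
A_0(v,w)&=\int(\nabla+\rho)v\cdot(\nabla-\rho)\bar w\,dx,\notag\\
M(v,w)&=\int(\dv F+|F|^2)v\bar w\,dx+\int(a-1)(\nabla+\rho-F)v\cdot(\nabla-\rho-F)\bar w\,dx.\label{def_M}
\end{align}
We write $A_l$ and $M_l$ for the forms associated with $\gamma_l$. The form $M$ is defined for all $v,w\in H^1_{\rm loc}(\R^n)$, and
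\begin{equation}\label{M_bound}
|M(v,w)|\lesssim\int m\,(|\nabla v|+\lambda|v|)(|\nabla w|+\lambda|w|)\,dx\lesssim[v]\,[w],
\end{equation}
where
\[
[v]^2=\int m\,(|\nabla v|^2+\lambda^2|v|^2)\,dx.
\]

The symbol of $A_0$ and its zero set are
\[
p(\xi)=|\xi|^2-\tau^2-2i\rho\cdot\xi,\qquad
\Sigma_\rho=\{\xi\in\R^n:|\xi|=\tau,\ \xi\cdot\rho=0\}.
\]
The set $\Sigma_\rho$ is a sphere of codimension two, and $1/|p|$ is locally integrable. Following \cite{HT13}, let $X$ be the Hilbert space of tempered distributions whose Fourier transform is a function with
\[
\norm{v}_X^2=\int|p(\xi)||\hat v(\xi)|^2\,d\xi<\infty.
\]
Given $L\ge8$, we split $v=v^\flat+v^\sharp$ by restricting $\hat v$ to $|\xi|\le L\lambda$ and to $|\xi|>L\lambda$. In the second region $|p|\simeq|\xi|^2$, and so
\begin{equation}\label{high}
\norm{v^\sharp}_X\simeq\norm{\nabla v^\sharp}_{L^2}\ge L\lambda\norm{v^\sharp}_{L^2}.
\end{equation}
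The function $v^\flat$ is smooth and has an integrable Fourier transform. Thus $H^1(\R^n)\subset X\subset H^1_{\rm loc}(\R^n)$. On $X\times X$ we define $A_0(v,w)=\int p\,\hat v\,\overline{\hat w}\,d\xi$ and $A=A_0+M$. This agrees with the integrals above if one argument has compact support, or if both are in $H^1(\R^n)$.

By \eqref{coeff} there are $c,C>0$, independent of $L$, such that
\[
\re A(v^\sharp,v^\sharp)=\int a\left(|(\nabla-F)v^\sharp|^2-\tau^2|v^\sharp|^2\right)dx
\ge c\norm{\nabla v^\sharp}_{L^2}^2-C\lambda^2\norm{v^\sharp}_{L^2}^2.
\]
In view of \eqref{high} we can fix $L$, depending only on $\Omega$ and $K$, so that
\begin{equation}\label{high_coercive}
\re A_l(v^\sharp,v^\sharp)\gtrsim\norm{v^\sharp}_X^2,\qquad v\in X,\quad l=1,2.
\end{equation}

At low frequencies we will use the bound
\begin{equation}\label{level}
\big|\{\xi:|\xi|\le L\lambda,\ |p(\xi)|\le y\lambda^2\}\big|\lesssim y^2\lambda^n,\qquad y>0.
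\end{equation}
For $y\le1/10$ it holds because the set lies within distance $Cy\lambda$ of $\Sigma_\rho$, and for larger $y$ it is trivial. It implies $\int_{|\xi|\le L\lambda}|p|^{-1}d\xi\lesssim\lambda^{n-2}$, whence
\begin{equation}\label{crude}
\norm{v}_{H^1(B)}\lesssim\lambda^{n/2}\norm{v}_X.
\end{equation}
In particular $M$ is bounded on $X\times X$. Its norm may be large, but the next lemma shows that this is caused by few directions.

We use Cwikel's theorem \cite{Cwi77}, see also \cite[Th. 4.2]{Sim05}, with exponent four. It states that if $f\in L^4(\R^n)$ and $|\{|g|>y\}|\le Gy^{-4}$ for all $y>0$, then $f(x)g(-i\nabla)$ is compact on $L^2(\R^n)$, and its singular values $\mu_1\ge\mu_2\ge\cdots$ satisfy
\begin{equation}\label{cwikel}
\mu_j^4\le C_n\,j^{-1}G\norm{f}_{L^4}^4.
\end{equation}

\begin{lemma}\label{lem_Z}
There is a closed subspace $Z\subset X$ with $\codim Z\lesssim\eps\lambda^{n-2}$ such that
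\[
[v^\flat]\lesssim\eps^{1/4}\norm{v}_X,\qquad v\in Z.
\]
\end{lemma}
\begin{proof}
We identify $X$ with $L^2(\R^n)$ by the unitary Fourier multiplier $|p|^{1/2}$. The $n+1$ operators
\[
v\mapsto m^{1/2}\lambda v^\flat,\qquad v\mapsto m^{1/2}\p_{x_i}v^\flat,\quad i=1,\dots,n,
\]
then take the form $m^{1/2}g(-i\nabla)$, where $g$ is supported in $|\xi|\le L\lambda$ and $|g|\lesssim\lambda|p|^{-1/2}$. By \eqref{level} we may take $G\lesssim\lambda^n$ in \eqref{cwikel}, and \eqref{m_bound} gives
\[
\mu_j^4\lesssim j^{-1}\lambda^n\norm{m}_{L^2}^2\lesssim j^{-1}\eps^2\lambda^{n-2}.
\]
Each operator therefore has at most $C\eps\lambda^{n-2}$ singular values larger than $\eps^{1/4}$. We let $Z$ be the orthogonal complement of all the corresponding singular vectors in $X$.
\end{proof}

Let $S$ be the unitary Fourier multiplier on $X$ with symbol $p/|p|$ for $|\xi|\le L\lambda$ and $1$ elsewhere. Our trial space is
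\[
X_0=\{v\in Z:Sv\in Z\},
\]
and our test space is $SX_0$. Both are closed subspaces of $Z$, and in $X$ they have the same codimension
\begin{equation}\label{codim}
d\lesssim\eps\lambda^{n-2}.
\end{equation}

\begin{theorem}\label{th_stab}
There is $\eps_0\in(0,1]$, depending only on $\Omega$ and $K$, such that for $\eps\le\eps_0$ there holds
\[
\norm{v}_X^2\lesssim\re A_l(v,Sv),\qquad v\in X_0,\quad l=1,2.
\]
\end{theorem}
\begin{proof}
We have $(Sv)^\flat=Sv^\flat$ and $(Sv)^\sharp=v^\sharp$, and $A_0$ does not couple low and high frequencies. Hence
\[
A(v,Sv)=\norm{v^\flat}_X^2+A(v^\sharp,v^\sharp)+M(v^\flat,Sv^\flat)+M(v^\flat,v^\sharp)+M(v^\sharp,Sv^\flat).
\]
Lemma \ref{lem_Z} gives $[v^\flat]+[Sv^\flat]\lesssim\eps^{1/4}\norm{v}_X$, while $[v^\sharp]\lesssim\norm{v}_X$ by \eqref{m_bound} and \eqref{high}. By \eqref{M_bound}, the last three terms are at most $C\eps^{1/4}\norm{v}_X^2$ in modulus. The claim follows from \eqref{high_coercive}.
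\end{proof}

\begin{remark}
Theorem \ref{th_stab} plays the role that the Lipschitz estimate of \cite[Th. 3.1]{BO23} plays in that paper. Its constant does not depend on the number of constraints, and its proof uses no unique continuation property for $\gamma_l$.
\end{remark}

\section{Finite dimensional families of solutions}\label{sec:Fam}

From now on $\eps\le\eps_0$. We write $e_\xi(x)=e^{i\xi\cdot x}$. For $\xi\in\Sigma_\rho$ the vector $\zeta=\rho+i\xi$ satisfies $\zeta\cdot\zeta=0$ and $|\zeta|\lesssim\lambda$, and
\begin{equation}\label{free}
A_0(e_\xi,w)=A_0(w,e_\xi)=0\quad\text{for compactly supported }w\in H^1(\R^n).
\end{equation}
We will measure the residual of $e_\xi$ by the quantity $\mathcal R(\xi)>0$ given by
\[
\mathcal R(\xi)^2=\eps^{1/2}+\sum_{l=1}^2\int_{|k|\le2L\lambda}
\frac{|k|^2\big(|\hat F_l(k)|^2+\lambda^2|\widehat{a_l-1}(k)|^2\big)}{|p(\xi+k)|}\,dk.
\]
The numerators are $O(\lambda^2)$, so \eqref{level} shows that $\mathcal R(\xi)^2\lesssim\lambda^n$. On average $\mathcal R$ is small, see \eqref{R_mean} below.

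\begin{lemma}\label{lem_res}
For $\xi\in\Sigma_\rho$, $w\in Z$ and $l=1,2$ there holds
\[
|M_l(e_\xi,w)|+|M_l(w,e_\xi)|\lesssim\mathcal R(\xi)\norm{w}_X.
\]
\end{lemma}
\begin{proof}
By the first inequality in \eqref{M_bound}, together with \eqref{m_bound} and \eqref{high},
\[
|M(e_\xi,w^\sharp)|\lesssim\lambda\norm{m}_{L^2}\norm{w^\sharp}_X\lesssim\eps\norm{w}_X.
\]
For the low frequencies we write $M(e_\xi,w^\flat)=I+J$, where
\[
I=\int(\dv F)\,e_\xi\overline{w^\flat}\,dx+\int(a-1)\,e_\xi\,\zeta\cdot(\nabla-\rho)\overline{w^\flat}\,dx.
\]
The remaining terms of \eqref{def_M} satisfy
\[
|J|\lesssim\int V\,(|w^\flat|+\lambda^{-1}|\nabla w^\flat|)\,dx,\qquad V=|F|^2+\lambda|a-1||F|.
\]
By \eqref{coeff} we have $V\lesssim\lambda^2m$ and $\norm{V}_{L^1}\lesssim1$. The Cauchy--Schwarz inequality and Lemma \ref{lem_Z} give
\[
|J|\lesssim\norm{V}_{L^1}^{1/2}[w^\flat]\lesssim\eps^{1/4}\norm{w}_X.
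\]
Since $\zeta\cdot\zeta=0$, we have $\zeta\cdot(-i(\xi+k)-\rho)=-i\zeta\cdot k$, and therefore
\[
I=\int_{|\xi+k|\le L\lambda}\left(ik\cdot\hat F(k)-i(\zeta\cdot k)\,\widehat{a-1}(k)\right)\overline{\hat w(\xi+k)}\,dk.
\]
Here $|k|\le2L\lambda$, so $|I|\lesssim\mathcal R(\xi)\norm{w}_X$ by the Cauchy--Schwarz inequality.

Finally, $\overline{M(w,e_\xi)}$ is obtained from $M(e_\xi,w)$ by replacing $\rho$ with $-\rho$. This changes neither $|p|$ nor $\Sigma_\rho$, so the same estimates apply with the same space $Z$.
\end{proof}

Let $\xi,\eta\in\Sigma_\rho$ and $k=\eta-\xi$. Then $(\rho+i\xi)\cdot(\rho+i\eta)=|k|^2/2$, and \eqref{def_M} gives
\[
M(e_\xi,e_\eta)=\int e^{-ik\cdot x}\left(-\tfrac12|k|^2(a-1)+ik\cdot aF+a|F|^2\right)dx.
\]
Thus $(M_1-M_2)(e_\xi,e_\eta)=t_\lambda(\eta-\xi)$, where
\begin{equation}\label{def_t}
t_\lambda(k)=\int e^{-ik\cdot x}\left(-\tfrac12|k|^2(a_1-a_2)+ik\cdot(a_1F_1-a_2F_2)+W\right)dx
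\end{equation}
and $W=a_1|F_1|^2-a_2|F_2|^2$.

For matrices we write $\norm{\cdot}_{\rm tr}$ and $\norm{\cdot}_{\rm HS}$ for the trace norm and the Hilbert--Schmidt norm. The boundary data enter through the following lemma.

\begin{lemma}\label{lem_matrix}
Suppose that $\delta=0$. Let $\xi_1,\dots,\xi_N,\eta_1,\dots,\eta_N\in\Sigma_\rho$, and define the matrix $T$ by $T_{ji}=t_\lambda(\eta_j-\xi_i)$. There are a subspace $\mathcal V\subset\C^N$ of codimension at most $2d$ and a matrix $E$ such that
\begin{equation}\label{T_plus_E}
(T+E)c=0,\qquad c\in\mathcal V,
\end{equation}
and
\begin{equation}\label{E_bound}
\norm{E}_{\rm tr}\lesssim\sum_{j=1}^N\left(\mathcal R(\xi_j)^2+\mathcal R(\eta_j)^2\right).
\end{equation}
\end{lemma}
\begin{proof}
By Theorem \ref{th_stab}, the Lax--Milgram lemma and Lemma \ref{lem_res}, there are unique $z_{l,i}\in X_0$ with
\begin{equation}\label{constrained}
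A_l(z_{l,i},w)+M_l(e_{\xi_i},w)=0,\qquad w\in SX_0,
\end{equation}
and $\norm{z_{l,i}}_X\lesssim\mathcal R(\xi_i)$. We set
\[
E_{ji}=M_1(z_{1,i},e_{\eta_j})-M_2(z_{2,i},e_{\eta_j}).
\]
By Lemma \ref{lem_res} there are $y_{l,j}\in Z$ with $M_l(\cdot,e_{\eta_j})=(\cdot,y_{l,j})_X$ on $Z$ and $\norm{y_{l,j}}_X\lesssim\mathcal R(\eta_j)$. The matrix with entries $(z_{l,i},y_{l,j})_X$ factors through $X$ as a product of two Hilbert--Schmidt operators. Its trace norm is therefore at most $(\sum_i\norm{z_{l,i}}_X^2)^{1/2}(\sum_j\norm{y_{l,j}}_X^2)^{1/2}$, which proves \eqref{E_bound}.

For $c\in\C^N$ write $v_0(c)=\sum_ic_ie_{\xi_i}$ and $z_l(c)=\sum_ic_iz_{l,i}$. The functional $A_1(z_1(c),\cdot)+M_1(v_0(c),\cdot)$ on $X$ depends linearly on $c$, and it vanishes on the space $SX_0$ of codimension $d$. Hence
\begin{equation}\label{exact}
A_1(z_1(c),w)+M_1(v_0(c),w)=0\quad\text{for all }w\in X,
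\end{equation}
whenever $c$ belongs to a certain subspace $\mathcal V_1\subset\C^N$ of codimension at most $d$.

Let $c\in\mathcal V_1$ and $v_1=v_0(c)+z_1(c)$. By \eqref{free} and \eqref{exact}, $A_1(v_1,w)=0$ for all compactly supported $w\in H^1(\R^n)$. That is, $u_1=e^{\rho\cdot x-b_1}v_1$ solves $\dv(\gamma_1\nabla u_1)=0$ in $\R^n$. Let $u_2\in H^1_{\rm loc}(\R^n)$ be equal to $u_1$ outside $\Omega$ and solve $\dv(\gamma_2\nabla u_2)=0$ in $\Omega$, and put $v_2=e^{-\rho\cdot x+b_2}u_2$. Then $v_2-v_1$ is in $H^1(\R^n)$ and is supported in $B$. As $\gamma_1=\gamma_2$ outside $\Omega$, for compactly supported $w\in H^1(\R^n)$ we have
\[
A_2(v_2,w)=\ell_c(w),\qquad\text{where}\quad
\ell_c(w)=\big\langle(\Lambda_{\gamma_2}-\Lambda_{\gamma_1})(u_1|_{\p\Omega}),\,e^{-\rho\cdot x-b_2}w\big\rangle.
\]
Subtracting $A_1(v_1,w)=0$ gives
\begin{equation}\label{identity}
A_0(v_2-v_1,w)+M_2(v_2,w)-M_1(v_1,w)=\ell_c(w).
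\end{equation}
Every term depends only on $w|_B$, so \eqref{identity} holds for all $w\in H^1_{\rm loc}(\R^n)$.

The function $\tilde z(c)=v_2-v_0(c)=z_1(c)+(v_2-v_1)$ belongs to $X$ and depends linearly on $c\in\mathcal V_1$. We define
\[
\mathcal V=\{c\in\mathcal V_1:\tilde z(c)\in X_0\},
\]
which has codimension at most $2d$ in $\C^N$. Adding \eqref{exact} and \eqref{identity} gives $A_2(\tilde z(c),w)+M_2(v_0(c),w)=\ell_c(w)$ for $w\in X$. By \eqref{constrained},
\begin{equation}\label{z_diff}
A_2(\tilde z(c)-z_2(c),w)=\ell_c(w),\qquad w\in SX_0.
\end{equation}
On the other hand, taking $w=e_{\eta_j}$ in \eqref{identity} and using \eqref{free}, we obtain
\begin{equation}\label{entries}
\big((T+E)c\big)_j=M_2(\tilde z(c)-z_2(c),e_{\eta_j})-\ell_c(e_{\eta_j}).
\end{equation}
So far we have not used that $\delta=0$. This assumption gives $\ell_c=0$. For $c\in\mathcal V$, Theorem \ref{th_stab} and \eqref{z_diff} then imply $\tilde z(c)=z_2(c)$, and \eqref{T_plus_E} follows from \eqref{entries}.
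\end{proof}

We now choose the parameters at random. Fix $0<r\le\lambda$ and let
\[
N=\lceil\lambda^{n-2}\rceil.
\]
Let $\tau$ be uniform on $[\lambda,2\lambda]$, and let $\rho/\tau$ be independent of it and uniform on the unit sphere. As $n\ge3$, the set
\[
\{(\xi,\eta)\in\Sigma_\rho\times\Sigma_\rho:|\eta-\xi|=r\}
\]
is nonempty, and the orthogonal group of $\rho^\perp$ acts transitively on it. Given $\rho$, we draw $N$ independent pairs $(\xi_j,\eta_j)$ from the invariant probability measure on this set. Each $\xi_j$ and each $\eta_j$ is then uniform on $\Sigma_\rho$. The joint law of all the vectors is invariant under $O(n)$, so $\eta_j-\xi_j$ is uniform on the sphere of radius $r$ in $\R^n$. We write $\E$ for the expectation.

\begin{lemma}\label{lem_mean}
Let $\xi$ be any of the points $\xi_j$, $\eta_j$. There holds
\begin{equation}\label{mean1}
\E\,|p(\xi+k)|^{-1}\lesssim(\lambda|k|)^{-1},\qquad k\ne0.
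\end{equation}
Moreover, for $i\ne j$ and Borel functions $f\ge0$,
\begin{equation}\label{mean2}
\E f(\eta_j-\xi_i)\lesssim\lambda^{2-n}\int_{|k|\le4\lambda}f(k)|k|^{-2}\,dk.
\end{equation}
\end{lemma}
\begin{proof}
Given $\tau$, the orthonormal pair $(\xi/\tau,\rho/\tau)$ is uniformly distributed. Thus
\[
p(\xi+k)=|k|^2+2\xi\cdot k-2i\rho\cdot k=2\tau|k|(y_0+y_1-iy_2),
\]
where $y_0=|k|/(2\tau)$ and $(y_1,y_2)$ has the law of two coordinates of a uniform point on $S^{n-1}$. The variable $y_2$ has bounded density. Further, $y_1=(1-y_2^2)^{1/2}y$, where $y$ is independent of $y_2$ and has density $c_n(1-y^2)^{(n-4)/2}$, which belongs to $L^{5/3}(-1,1)$. By H\"older's inequality, $\E|h+y|^{-1/3}\lesssim1$ uniformly in $h\in\R$. Hence
\[
\E\,|y_0+y_1-iy_2|^{-1}\le\E\big(|y_0+y_1|^{-1/3}|y_2|^{-2/3}\big)
\lesssim\int_{-1}^1(1-y_2^2)^{-1/6}|y_2|^{-2/3}\,dy_2\lesssim1,
\]
which proves \eqref{mean1}.

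Given $\rho$, the points $\xi_i$ and $\eta_j$, $i\ne j$, are independent and uniform on $\Sigma_\rho$. The angle $\vartheta$ between them has density proportional to $\sin^{n-3}\vartheta$ on $(0,\pi)$. Their distance $\sigma=2\tau\sin(\vartheta/2)$ therefore has density
\[
c_n\tau^{2-n}\sigma^{n-3}\Big(1-\frac{\sigma^2}{4\tau^2}\Big)^{(n-4)/2}
\lesssim\lambda^{2-n}\sigma^{n-3}\Big(\frac{\lambda}{2\tau-\sigma}\Big)^{1/2},\qquad0<\sigma<2\tau.
\]
After averaging over $\tau$, the density is at most $C\lambda^{2-n}\sigma^{n-3}$ and vanishes for $\sigma>4\lambda$. Since the law of $\eta_j-\xi_i$ is rotation invariant, \eqref{mean2} follows.
\end{proof}

Inserting \eqref{mean1} in the definition of $\mathcal R$, we get
\begin{equation}\label{R_mean}
\E\,\mathcal R(\xi)^2\lesssim\eps^{1/2}+\sum_{l=1}^2\left(\lambda^{-1}\norm{F_l}_{L^2}\norm{\nabla F_l}_{L^2}+\lambda^2\norm{a_l-1}_{L^2}^2\right)\lesssim\eps^{1/2}.
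\end{equation}
The function $W$ in \eqref{def_t} is only bounded in $L^1$, so we treat its large values separately. Let
\[
\omega=\omega(\lambda)=\int_{\{|W|>\eps^{-1/2}\}}|W|\,dx.
\]

\begin{proposition}\label{prop_t}
Suppose that $\delta=0$. For $0<r\le\lambda$ there holds
\[
\int_{S^{n-1}}|t_\lambda(r\nu)|\,d\nu\lesssim(1+r)\eps^{1/4}+\omega.
\]
\end{proposition}
\begin{proof}
Write $W=W'+W''$, where $W''$ is the restriction of $W$ to $\{|W|>\eps^{-1/2}\}$. Let $t''(k)=\int e^{-ik\cdot x}W''\,dx$ and $t'=t_\lambda-t''$, and split $T=T'+T''$ accordingly. For each $x$ the matrix with entries $e^{-i\eta_j\cdot x}e^{i\xi_i\cdot x}$ has rank one and norm $N$. Hence
\begin{equation}\label{T2}
\norm{T''}_{\rm tr}\le N\omega.
\end{equation}
We have $\norm{W'}_{L^1}\lesssim1$ and $\norm{W'}_{L^2}^2\lesssim\eps^{-1/2}$. Since $|k|^{-2}$ is integrable near the origin, Plancherel's theorem and \eqref{coeff} give
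\begin{align*}
\int_{|k|\le4\lambda}\frac{|t'(k)|^2}{|k|^2}\,dk
&\lesssim\lambda^2\norm{a_1-a_2}_{L^2}^2+\norm{a_1F_1-a_2F_2}_{L^2}^2+\norm{W'}_{L^1}^2+\norm{W'}_{L^2}^2\\
&\lesssim\eps^{-1/2}.
\end{align*}
Also $|t'(k)|\lesssim r^2\eps/\lambda+r+1\lesssim1+r$ for $|k|=r$. We use the latter bound for the diagonal entries of $T'$, and \eqref{mean2} for the others, to obtain
\begin{equation}\label{T1}
\E\norm{T'}_{\rm HS}^2\lesssim N(1+r)^2+N^2\lambda^{2-n}\eps^{-1/2}\lesssim N(1+r)^2\eps^{-1/2}.
\end{equation}

Fix the random vectors and apply Lemma \ref{lem_matrix}. Let $P$ be the orthogonal projection onto $\mathcal V$, and let $Q=1-P$. By \eqref{codim} the rank of $Q$ is at most $C\eps N$. There holds
\begin{equation}\label{T_split}
T=(T+E)P-EP+T''Q+T'Q,
\end{equation}
and the first term on the right vanishes. We have $\norm{T'Q}_{\rm tr}\le\norm{T'}_{\rm HS}\norm{Q}_{\rm HS}$ and $\sum_j|T_{jj}|\le\norm{T}_{\rm tr}$. Together with \eqref{E_bound} and \eqref{T2} this yields
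\[
\sum_{j=1}^N|t_\lambda(\eta_j-\xi_j)|
\lesssim\sum_{j=1}^N\left(\mathcal R(\xi_j)^2+\mathcal R(\eta_j)^2\right)+N\omega+(\eps N)^{1/2}\norm{T'}_{\rm HS}.
\]
The subspaces no longer appear, and both sides are Borel functions of the random vectors. We take expectations, use \eqref{R_mean} and \eqref{T1}, and divide by $N$.
\end{proof}

It remains to let $\lambda\to\infty$. The last step below is the usual passage from the Schr\"odinger potential to the conductivity, cf. \cite{Bro96}.

\begin{theorem}[Uniqueness]\label{th_unique}
Let $n\ge3$ and let $\Omega\subset\R^n$ be a bounded Lipschitz domain. Suppose that $\gamma_1,\gamma_2\in H^1(\Omega)\cap L^\infty(\Omega)$ are real and bounded below by a positive constant. If $\Lambda_{\gamma_1}=\Lambda_{\gamma_2}$, then $\gamma_1=\gamma_2$.
\end{theorem}
\begin{proof}
By Lemma \ref{lem_bdry} the traces agree, and we extend the conductivities as in Section \ref{sec:setting}. Write $\theta=\beta_1-\beta_2$ and consider the compactly supported distribution
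\[
q(\psi)=\int\left(-\nabla\theta\cdot\nabla\psi+(|\nabla\beta_1|^2-|\nabla\beta_2|^2)\psi\right)dx.
\]
As $\lambda\to\infty$, we have $F_l\to\nabla\beta_l$ in $L^2$, while $a_l$ stays bounded and tends to $1$ in measure. Hence $a_lF_l\to\nabla\beta_l$ and $W\to|\nabla\beta_1|^2-|\nabla\beta_2|^2$ in $L^1$. It follows that $t_\lambda(k)\to q(e_{-k})$ locally uniformly in $k$. Moreover, by \eqref{eps_to_0} the measure of $\{|W|>\eps^{-1/2}\}$ tends to zero, so that $\omega\to0$.

Proposition \ref{prop_t} now gives $q(e_{-k})=0$ on every sphere $|k|=r>0$. Thus $q=0$. By mollification and dominated convergence, $q(\psi)=0$ for all $\psi\in H^1(\R^n)\cap L^\infty(\R^n)$. For $\psi=e^{\beta_1+\beta_2}\theta$ the product rule gives
\begin{equation}\label{energy}
q(\psi)=-\int e^{\beta_1+\beta_2}|\nabla\theta|^2\,dx.
\end{equation}
Hence $\nabla\theta=0$, and $\theta=0$ because it has compact support.
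\end{proof}

\begin{remark}
The exponent two reflects the codimension of $\Sigma_\rho$. The number of constraints is at most a constant times $\lambda^n\norm{m}_{L^2}^2/\eps$, and it has to be small compared with $N\simeq\lambda^{n-2}$. We do not know whether \eqref{main} holds in $W^{1,p}\cap L^\infty$ for some $p<2$.
\end{remark}

\section{Perturbation analysis}\label{sec:Pert}

We now allow $\delta>0$. Logarithmic stability was proved by Alessandrini \cite{Ale88}, and was extended to $C^{1,\alpha}$ conductivities in \cite{CGR13}. The argument above gives such an estimate under slightly more than one derivative in $L^2$, which still allows discontinuous conductivities. In this section constants may also depend on $s$.

\begin{theorem}[Stability]\label{th_pert}
Let $n\ge3$, let $\Omega\subset\R^n$ be a bounded Lipschitz domain, and let $1<s<3/2$. Suppose that
\[
\norm{\log\gamma_l}_{H^s(\Omega)}+\norm{\log\gamma_l}_{L^\infty(\Omega)}\le K,\qquad l=1,2,
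\]
and that $0<\delta\le1/2$. Then, for some $\alpha=\alpha(n,s)>0$,
\[
\norm{\log\gamma_1-\log\gamma_2}_{H^1(\Omega)}\lesssim|\log\delta|^{-\alpha}.
\]
\end{theorem}
\begin{proof}
We may assume that $\delta$ is small, and we use it only as an upper bound for the difference of the data.

We first reduce to equal traces. By Lemma \ref{lem_bdry} there is $h\simeq\delta$ with $|\beta_1-\beta_2|\le h$ on $\p\Omega$. Let
\[
f=\tfrac12\big(|\beta_1-\beta_2+h|-|\beta_1-\beta_2-h|\big)
\]
be the truncation of $\beta_1-\beta_2$ at the levels $\pm h$. The map $u\mapsto|u|$ is bounded on $H^s$ for $0\le s<3/2$, see \cite{BM91}. Hence $\norm{f}_{H^s(\Omega)}\lesssim1$, and $\norm{f}_{H^1(\Omega)}\lesssim\delta^{1-1/s}$ by interpolation. Replacing $\beta_2$ by $\beta_2+f$ makes the traces equal, and it changes $\Lambda_{\gamma_2}$ by $O(\delta)$ because $|f|\le h$. So we may assume that the traces agree. The extensions of Section \ref{sec:setting} are then bounded in $H^s(\R^n)$. For $\beta_2$ this holds because extension by zero is bounded on $H^{s-1}(\Omega)$, see \cite[Section 1.4.4]{Gri85}, which we apply to $\nabla(\beta_2-\beta_1)$.

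Next we return to the proof of Lemma \ref{lem_matrix}. By \eqref{crude} and the bound $\mathcal R^2\lesssim\lambda^n$, the norm $\norm{v_1}_{H^1(B)}$ is at most a constant times a power of $\lambda$ times $|c|$. Thus
\[
|\ell_c(w)|\lesssim\delta e^{C\lambda}|c|\,\norm{w}_{H^1(B)}.
\]
For $c\in\mathcal V$, Theorem \ref{th_stab} and \eqref{z_diff} give $\norm{\tilde z(c)-z_2(c)}_X\lesssim\delta e^{C\lambda}|c|$, and then \eqref{entries} gives $|(T+E)c|\lesssim\delta e^{C\lambda}|c|$. Here $C$ increases from one occurrence to the next. The first term on the right of \eqref{T_split} therefore has trace norm at most a constant times $N\delta e^{C\lambda}$, and Proposition \ref{prop_t} becomes
\begin{equation}\label{t_pert}
\int_{S^{n-1}}|t_\lambda(r\nu)|\,d\nu\lesssim(1+r)\eps^{1/4}+\omega+\delta e^{C\lambda},\qquad0<r\le\lambda.
\end{equation}

The $H^s$ bound gives $\eps+\norm{F_l-\nabla\beta_l}_{L^2}\lesssim\lambda^{1-s}$. In particular $\eps\le\eps_0$ for all $\lambda$ larger than a constant. Choose $\kappa\in(0,1]$ with $H^{s-1}(\R^n)\subset L^{2+2\kappa}(\R^n)$. Then $W$ and $|\nabla\beta_l|^2$ are bounded in $L^{1+\kappa}$. Hence $\omega\lesssim\eps^{\kappa/2}$, and by H\"older's inequality
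\begin{equation}\label{holder}
\int|g||\nabla\beta_l|^2\,dx\lesssim\norm{g}_{L^2}^\kappa\quad\text{if }\norm{g}_{L^2}+\norm{g}_{L^\infty}\lesssim1.
\end{equation}
Put $\mu=\kappa(s-1)/4$. Using \eqref{holder} with $g=a_l-1$, we see from \eqref{def_t} that
\[
|t_\lambda(k)-q(e_{-k})|\lesssim(1+|k|)^2\lambda^{-\mu}.
\]
Together with \eqref{t_pert} this yields
\begin{equation}\label{q_low}
\int_{|k|\le R}|q(e_{-k})|\,dk\lesssim R^{n+2}\big(\lambda^{-\mu}+\delta e^{C\lambda}\big),\qquad1\le R\le\lambda.
\end{equation}

Finally, let $\psi$ be as in \eqref{energy}. It is bounded in $H^1\cap L^\infty\cap L^1$. Let $\Pi=\chi(-i\nabla/R)$, where $\chi\in C_0^\infty(B(0,1))$ is real, even and equal to one near the origin. By Fourier inversion, $|q(\Pi\psi)|$ is bounded by a constant times the left-hand side of \eqref{q_low}. By \eqref{holder},
\[
|q(\psi-\Pi\psi)|\lesssim\norm{(1-\Pi)\nabla\theta}_{L^2}\norm{\nabla\psi}_{L^2}+\norm{(1-\Pi)\psi}_{L^2}^\kappa
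\lesssim R^{1-s}+R^{-\kappa}.
\]
Thus \eqref{energy} and the Poincar\'e inequality give
\[
\norm{\theta}_{H^1}^2\lesssim R^{-\mu}+R^{n+2}\big(\lambda^{-\mu}+\delta e^{C\lambda}\big).
\]
The claim follows by taking $\lambda=|\log\delta|/(2C)$ and $R=\lambda^{\mu/(2n+4)}$.
\end{proof}

\end{document}
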